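\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{cond}{Condition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\sd}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}

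\begin{document}

\title{\bf Persistence and destruction of lower-dimensional\\ invariant tori with prescribed frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a resonant maximal torus of a non-degenerate integrable Hamiltonian, foliated into tori of dimension at least two with a Bryuno frequency vector. We determine when every small analytic perturbation leaves a nearby torus with that frequency, analytic in a fixed strip. This happens if and only if the codimension is one and the unperturbed Hamiltonian satisfies a saddle condition. For reversible systems the saddle condition alone is necessary and sufficient, in any codimension. For a convex Hamiltonian, in codimension at least four and with any Diophantine frequency, arbitrarily small analytic perturbations destroy all such tori of bounded H\"older norm. For an indefinite Hamiltonian we give an explicit perturbation which leaves no nearby continuous torus, for an open and dense set of values of the perturbation parameter.
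\end{abstract}

\section{Introduction}

Let $\varphi=(\alpha,\beta)\in\T^d\times\T^r$ and $I=(A,B)\in\R^d\times\R^r$ be conjugate variables, with $\T=\R/2\pi\Z$, and take a real-analytic Hamiltonian
\begin{equation}\label{H}
H(\varphi,I)=H_0(I)+P(\varphi,I),\qquad \partial_IH_0(0)=\bar\om:=(\om,0),\qquad
S:=\partial^2_IH_0(0)=\begin{pmatrix}S_{AA}&S_{AB}\\ S_{BA}&S_{BB}\end{pmatrix},
\end{equation}
where $\om\in\R^d$ has rationally independent components. The functions $H_0$ and $P$ are holomorphic for $|{\rm Im}\,\varphi_j|<\rho$, $|I|<\rho$, and $|P|_\rho$ is the supremum of $|P|$ on that domain.

When $P=0$ the resonant torus $I=0$ is foliated into the invariant tori $\beta=\beta_0$, which have codimension $r$ in it. By an \emph{$\om$-torus} of $H$ we mean a continuous map
\[
\theta\in\T^d\ \longmapsto\ (\alpha,\beta,I)=(\theta+a(\theta),\ \beta_0+b(\theta),\ I(\theta))
\]
which sends each line $t\mapsto\theta+\om t$ to a solution. Here $u:=(a,b,I)$ is periodic and the averages $\av a$ and $\av b$ vanish. With $|\nu|=\sum_j|\nu_j|$, set
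\[
\|u\|_\sigma:=\sum_{\nu\in\Z^d}|u_\nu|\,\ee^{\sigma|\nu|},\qquad
\sd(K):=\min_{0<|\nu|\le K}|\om\cdot\nu|,\qquad
\cB(\om):=\sum_{m\ge0}2^{-m}\log\frac1{\sd(2^m)} .
\]
The Bryuno condition is $\cB(\om)<\infty$. A function is called \emph{reversible} if it is invariant under $(\alpha,\beta,A,B)\mapsto(-\alpha,\beta,A,-B)$.

\begin{cond}\label{c1}
The matrices $S_{BB}$ and $S_{AA}-S_{AB}S_{BB}^{-1}S_{BA}$ are definite, with opposite signs.
\end{cond}

Our first two results are an existence theorem and its converse.

\begin{theorem}\label{t1}
Assume $\cB(\om)<\infty$ and Condition \ref{c1}. For every $\delta>0$ there is $\e_0>0$ with the following property. If $|P|_\rho<\e_0$, and either $r=1$ or $H_0$ and $P$ are reversible, then $H$ has an $\om$-torus with $\|u\|_{\rho/4}\le\delta$.
\end{theorem}

\begin{theorem}\label{t2}
Assume $d\ge2$, $\cB(\om)<\infty$ and $\det S\ne0$. Suppose that $r\ge2$ or that Condition \ref{c1} fails. There is $\delta>0$ such that, for every $\sigma>0$, there are entire functions $P$, with $|P|_\rho$ arbitrarily small, for which $H$ has no $\om$-torus with $\|u\|_\sigma\le\delta$. If $H_0$ is reversible and Condition \ref{c1} fails, then $P$ can be taken reversible.
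\end{theorem}

\begin{rmk}
Say that \emph{persistence holds} if there is $\sigma>0$ such that, for every $\delta>0$, all sufficiently small $P$ admit an $\om$-torus with $\|u\|_\sigma\le\delta$. For $d\ge2$, $\cB(\om)<\infty$ and $\det S\neq0$ the two theorems give a complete classification: \emph{persistence holds if and only if $r=1$ and Condition \ref{c1} is satisfied}. In the reversible class it holds, for any $r$, if and only if Condition \ref{c1} is satisfied.
\end{rmk}

Theorem \ref{t2} leaves room for tori which are close to the unperturbed ones in a weaker norm. The next two results show that these may be absent as well. The first covers the convex case $T=1$.

\begin{theorem}\label{t3}
Let $d\ge2$, $r\ge4$ and $H_0=\om\cdot A+\frac12TA\cdot A+\frac12|B|^2$, with $T$ any symmetric matrix. Assume $\sd(K)\ge c_0K^{-\tau}$ for some $c_0,\tau>0$, and fix $\upsilon\in(0,1]$. There are $\rho>0$ and perturbations $P_j$, with $|P_j|_\rho\to0$, such that for every $C_0$ and all large $j$ the Hamiltonian $H_0+P_j$ has no $\om$-torus for which the $\upsilon$-H\"older norm of $(a,b)$ is at most $C_0$.
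\end{theorem}

\begin{theorem}\label{t4}
Let $d=r=4$ and $H_0=\om\cdot A+A_1A_3+A_2A_4+B_1B_3+B_2B_4$, and let $f$ be the real-analytic function \eqref{f}. For an open and dense set of $\e\in\R$ the Hamiltonian $H_0+\e f$ has no $\om$-torus with $\sup|b|\le1/4$ and $\sup|B|\le1/4$.
\end{theorem}

Theorem \ref{t1} contains the theorem of Corsi, Feola and Gentile \cite{CFG}, which is the case $r=1$, $H_0=\om\cdot A-\frac12|A|^2+\frac12B^2$, $P=\e f(\alpha,\beta)$. Condition \ref{c1} comes from Plotnikov and Kuznetsov \cite{PK}, who proved existence for $r=1$ and Diophantine $\om$. Corsi and Gentile \cite{CG} treated any $r$ and Bryuno $\om$ for the forced system $\om\cdot A+\frac12|B|^2+\e f(\alpha,\beta)$, with $f$ even in $\alpha$. For general $H_0$, results going back to Treshch\"ev \cite{Tre} require a non-degenerate perturbation. It has been expected that, at least for convex $H_0$, no assumption on the perturbation is needed; see the introduction of \cite{CG}. Theorem \ref{t3} disproves this expectation when it is read as a statement on all small analytic perturbations and slightly deformed tori. What remains open is listed in Remark \ref{open}.

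Two statements in the literature call for comment. For convex $H_0$, $r=1$ and Diophantine $\om$, the existence of an $\om$-torus is quoted in \cite{CFG,CG,Tru} from Cheng \cite{Ch}. Theorem \ref{t2} does not exclude such a torus, but it shows that one cannot require it to be close to an unperturbed torus in a fixed strip. Next, the preprint \cite{Tru} states existence under a saddle condition for every $r$, without reversibility, and its iteration yields tori which are analytic and bounded in a fixed strip. For $r\ge2$ this quantitative conclusion is incompatible with Theorems \ref{t2} and \ref{t3}. The normal form used there has no term bilinear in $\beta$ and $B$, whereas the skew-symmetric part of such a term cannot be removed; see Remark \ref{why}.

The proof of Theorem \ref{t1} is a Newton scheme. It uses Moser's counterterms \cite{M}, Percival's action \cite{P} and the moving frame of Salamon and Zehnder \cite{SZ}. As in \cite{CFG,CG,PK,Tru}, the torus is located at an extremum of the averaged action, and the sign which controls the small divisors is the one exploited in \cite{CFG,PK}. The new point is that, in the moving frame, the linearised operator is inverted by a weighted Neumann series, so that neither resummation nor reducibility is needed. In the counterexamples we arrange that every candidate torus has a normal frequency $\om\cdot\nu$ which the nonlinearity cannot detune, and we force the harmonic $\nu$.

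\section{The range and bifurcation equations}\label{s2}

In this section and the next we assume the hypotheses of Theorem \ref{t1}. The replacement
\begin{equation}\label{scale}
H(\varphi,I)\ \longrightarrow\ t^{-1}H(\varphi,tI),\qquad t\neq0,
\end{equation}
multiplies $S$ by $t$ and does not change the motion of the angles. Taking $t=\pm1$, we may suppose $S_{BB}>0$. The blocks of $M:=S^{-1}$ then satisfy
\begin{equation}\label{M}
M_{11}<0,\qquad M_{22}-M_{21}M_{11}^{-1}M_{12}=S_{BB}^{-1}>0 ,
\end{equation}
and $M_{12}=0$ in the reversible case. For small $P$ the Legendre transform of $H$ is a function $L(\varphi,v)=L_0(v)+O(|P|_\rho)$, holomorphic for $|{\rm Im}\,\varphi_j|<\rho$ and $v$ in a fixed neighbourhood of $\bar\om$. One has $\partial L_0(\bar\om)=0$ and $\partial^2L_0(\bar\om)=M$.

Set $D:=\om\cdot\partial_\theta$, and let $D^{-1}$ be its inverse on the non-zero harmonics, extended by zero on the constants. We look for $q(\theta,\xi)=(\theta,\xi)+h(\theta,\xi)$, with $h$ periodic and $\xi\in\T^r$ a parameter, and for a counterterm $\lambda(\xi)\in\R^r$. Define
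\begin{equation}\label{E}
E:=D\big[L_v(q,Dq)\big]-L_\varphi(q,Dq),\qquad R:=E-(0,\lambda),\qquad W(\xi):=\av{L(q,Dq)} .
\end{equation}
If the \emph{range equation} $R=0$ and the \emph{bifurcation equation} $\lambda=0$ hold for some $\xi$, then $(q,L_v(q,Dq))$ is an $\om$-torus, up to a translation of $\theta$.

Let $\partial$ denote the Jacobian with respect to $(\theta,\xi)$, and let $\cL$ be the linearisation of $E$ at $q$. Put
\[
G:=\partial q,\qquad p:=L_v(q,Dq),\qquad \cM:=G^TL_{vv}G,\qquad \Omega:=G^T\partial p-(\partial p)^TG .
\]
With $\iota:=\diag(-1_d,1_r)$, we call $q$ \emph{symmetric} if $q(-\theta,\xi)=\iota q(\theta,\xi)$.

\begin{lemma}\label{ident}
One has
\begin{subequations}
\begin{align}
&G^T\cL(Gw)=D(\cM Dw)+\Omega Dw+G^T(\partial E)w,\label{ia}\\
&D\Omega=G^T\partial E-(\partial E)^TG,\label{ib}\\
&\av{G^TE}=-(0,\nabla W).\label{ic}
\end{align}
\end{subequations}
If $r=1$, or if $H$ is reversible and $q$ is symmetric, then for some $d\times r$ matrix $c(\xi)$
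\begin{equation}\label{id}
\av\Omega=\begin{pmatrix}0&c\\-c^T&0\end{pmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\cL w=D(L_{vv}Dw+L_{v\varphi}w)-L_{\varphi v}Dw-L_{\varphi\varphi}w$, with $L_{\varphi v}=L_{v\varphi}^T$. Moreover $\cL G=\partial E$ and $\partial p=L_{vv}DG+L_{v\varphi}G$. Hence
\[
\cL(Gw)=(\partial E)w+(\partial p)Dw+D(L_{vv}GDw)-L_{\varphi v}GDw,
\]
and multiplication by $G^T$ gives \eqref{ia}. Since $D\partial p=\partial E+L_{\varphi v}DG+L_{\varphi\varphi}G$, the matrix $D(G^T\partial p)-G^T\partial E$ is symmetric, which gives \eqref{ib}. The gradient of $L(q,Dq)$ in $(\theta,\xi)$ is $D(G^Tp)-G^TE$, and its average gives \eqref{ic}.

For $i,j\le d$ the entry $\Omega_{ij}=\partial_j(p\cdot\partial_iq)-\partial_i(p\cdot\partial_jq)$ has zero average. The lower right block of $\Omega$ is skew-symmetric, so it vanishes if $r=1$. In the reversible case $L(\iota\varphi,-\iota v)=L(\varphi,v)$. Thus $p(-\theta,\xi)=-\iota p(\theta,\xi)$, and that block is odd in $\theta$.
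\end{proof}

Write $\beta$ for the last $r$ components of $q$, and set
\[
g:=\av{\partial_\xi\beta},\qquad \chi:=D^{-1}\partial\beta,\qquad \ell:=\partial\lambda=(0,\partial_\xi\lambda),\qquad \kappa:=-g^T\partial_\xi\lambda .
\]
Then $\partial\beta=(0,g)+D\chi$, so that
\begin{equation}\label{GE}
G^T\partial E=-\diag(0,\kappa)+(D\chi)^T\ell+G^T\partial R,\qquad
\av{G^TR}=-(0,\nabla W+g^T\lambda).
\end{equation}
We shall see that, up to negligible terms, the operator in \eqref{ia} is
\begin{equation}\label{N}
\cN w:=D(\cM Dw)+\av\Omega Dw-\diag(0,\kappa)w+D(\chi^T\ell w)-\ell^T\chi Dw .
\end{equation}

\section{Convergence of the iterative scheme}\label{s3}

\subsection{The inductive assumption}

Fix a small $\g_0$ and set $\g_{j+1}:=\g_j^{3/2}$. Let $K_j$ be the largest power of $2$ such that $\min\{1,\sd(K_j)\}\ge\g_jK_j$. In particular $K_j\le\g_j^{-1}$ and $\sd(K_j)\ge\g_j$. Put
\[
s_j:=20K_j^{-1}\log(1/\g_j),\qquad \sigma_0:=\rho/2,\qquad \sigma_{j+1}:=\sigma_j-s_j .
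\]
If $K_j=2^m$ then $\log(1/\g_j)<l_m:=\log\big(2^{m+1}/\min\{1,\sd(2^{m+1})\}\big)$. The numbers $\log(1/\g_j)$ form a geometric sequence of ratio $3/2$, so $\sum_js_j\le60\sum_{2^m\ge K_0}2^{-m}l_m$. By the Bryuno condition, $\sigma_j\ge\rho/4$ for all $j$ if $\g_0$ is small.

For $X\subset\T^r$ let $X(t)$ be its open complex $t$-neighbourhood. Below, constants do not depend on $j$ or $\g_0$.

\begin{defi}
Let $X_j\subset\T^r$ be compact and non-empty. Let $h_j$ and $\lambda_j$ be holomorphic for $\xi\in\cO_j:=X_j(\g_j^3)$ and real for real arguments, with $q_j$ symmetric in the reversible case. They satisfy \emph{Property $j$} if, uniformly on $\cO_j$:
\begin{enumerate}
\item[(i)] $h_j$ is a trigonometric polynomial in $\theta$ of degree at most $K_j$, and $h_j$, $D^{-1}h_j$, $\lambda_j$ and their derivatives up to order $4$ have norm $\|\cdot\|_{\sigma_j}$ at most $\sum_{i<j}\g_i$;
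\item[(ii)] $\|R_j\|_{\sigma_j}\le\g_j^{20}$;
\item[(iii)] $X_j=\{\xi\in\cO_j\cap\T^r: W_j(\xi)\le\inf_{\cO_j\cap\T^r}W_j+\g_j^9\}$.
\end{enumerate}
\end{defi}

If $|P|_\rho$ is small, Property $0$ holds with $h_0=0$, $\lambda_0=0$ and $X_0=\T^r$. We now assume Property $j$ and drop the index $j$.

The norm $\|\cdot\|_\sigma$ is an algebra norm. By Taylor expansion of $L$, the quantities in \eqref{E} are uniformly analytic functions of $(h,Dh,D^2h)$ near the origin of that algebra. In particular $G-1$, $g-1$, $\cM-M$ and $\chi$ are $O(\g_0)$, while $\Omega$, the first derivatives of $c$ and $\kappa$, and the derivatives of $W$ up to order $3$ are bounded.

\subsection{Bounds on the linearised operator}

\begin{lemma}\label{sign}
For each $\xi\in\cO$ there are a real matrix $\hat c$ and a real symmetric matrix $\hat\kappa\ge0$ such that $c=\hat c+O(\g^3)$ and $\kappa=\hat\kappa+O(\g^3)$.
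\end{lemma}

\begin{proof}
Since $c$ and $\kappa$ have bounded derivatives, it suffices to take $\xi\in X$, where $c$ is real. By (iii), $W(\xi\pm\frac12\g^3e)\ge W(\xi)-\g^9$ for each real unit vector $e$. Taylor's formula gives $|\nabla W(\xi)|\le C\g^3$ and $\nabla^2W(\xi)\ge-C\g^3$. By \eqref{GE}, $\nabla W+g^T\lambda=O(\g^{20})$ on $\cO$. Thus $\lambda(\xi)=O(\g^3)$, and a Cauchy estimate gives $\nabla^2W(\xi)=\kappa(\xi)+O(\g^3)$.
\end{proof}

\begin{lemma}\label{solve}
Let $\Pi$ be the projection on the harmonics $|\nu|\le K$. For $\xi\in\cO$ the equation
\begin{equation}\label{newton}
\Pi\big(\cN w-(\partial\beta)^T\mu+G^TR\big)=0
\end{equation}
has a unique solution with $w=\Pi w$, $\av w=0$ and $\mu\in\mathbb C^r$. It satisfies $\|w\|_\sigma+|\mu|\le C\g^{18}$.
\end{lemma}

\begin{proof}
For $0<|\nu|\le K$ put $x=\om\cdot\nu$, so that $|x|\ge\g$. Define a Fourier multiplier $\Lambda$ on these harmonics by
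\[
\Lambda_\nu:=\diag(|x|1_d,m),\qquad m:=(x^21_r+\hat\kappa+\hat c^T\hat c)^{1/2}.
\]
By Lemma \ref{sign} the matrices $xm^{-1}$, $cm^{-1}$, $\kappa m^{-1}$ and $m^{-1}\kappa m^{-1}$ are bounded. Hence so are $D\Lambda^{-1}$, $\ell\Lambda^{-1}$ and $\Lambda^{-1}\ell^T$.

Let $\cN_0:=MD^2+\av\Omega D-\diag(0,\kappa)$. By \eqref{id} the symbol of $-\Lambda^{-1}\cN_0\Lambda^{-1}$ is
\[
\begin{pmatrix}M_{11}&(xM_{12}-\ii c)m^{-1}\\ m^{-1}(xM_{21}+\ii c^T)&m^{-1}(x^2M_{22}+\kappa)m^{-1}\end{pmatrix}.
\]
Its entries are bounded. The matrix $M_{21}M_{11}^{-1}c-c^TM_{11}^{-1}M_{12}$ vanishes, because $r=1$ or $M_{12}=0$. So the Schur complement of the block $M_{11}$ is
\begin{equation}\label{schur}
m^{-1}\big(x^2S_{BB}^{-1}+\kappa-c^TM_{11}^{-1}c\big)m^{-1}.
\end{equation}
By \eqref{M} and Lemma \ref{sign}, this is within $O(\g)$ of a real symmetric matrix which is at least $C^{-1}$. Hence $\Lambda^{-1}\cN_0\Lambda^{-1}$ has a bounded inverse.

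Each term of $\cN-\cN_0$ is the multiplication by a function $O(\g_0)$, with $D$ or $\ell^T$ on its left and $D$ or $\ell$ on its right. Thus $\Lambda^{-1}(\cN-\cN_0)\Lambda^{-1}$, restricted to the harmonics $0<|\nu|\le K$, has operator norm $O(\g_0)$ for $\|\cdot\|_\sigma$. A Neumann series now solves the non-zero harmonics of \eqref{newton}. Since the oscillating part of $\partial\beta$ is $D\chi$, we find
\[
w=w^0+w^1\mu,\qquad \|\Lambda w^0\|_\sigma\le C\g^{19},\qquad \|\Lambda w^1\|_\sigma\le C\g_0 .
\]
By \eqref{GE} the first $d$ components of the average of \eqref{newton} vanish identically. The others read
\[
g^T\mu+(\partial_\xi\lambda)^T\av{\chi Dw}=\av{(\partial_\xi q)^TR}.
\]
Here the coefficient of $\mu$ is $1+O(\g_0)$. So $\mu$ is uniquely determined, $|\mu|\le C\g^{19}$, and $\|w\|_\sigma\le C\g^{18}$.
\end{proof}

\begin{rmk}\label{why}
If Condition \ref{c1} fails, the last term of \eqref{schur} can cancel the first one; this is the difficulty noticed in the last remark of \cite{CFG}. If $r\ge2$ and there is no reversibility, $\av\Omega$ can have a lower right block $F\neq0$. It adds the gyroscopic term $-\ii xF$ inside the brackets in \eqref{schur}, with the same effect. Sections \ref{s4} and \ref{s5} turn these two possibilities into counterexamples.
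\end{rmk}

\subsection{The inductive step}

\begin{lemma}\label{step}
If $\g_0$ is small, $h_+:=h+\Pi(Gw)$ and $\lambda_+:=\lambda+\mu$ satisfy Property $j+1$ for some $X_+\subset X$.
\end{lemma}

\begin{proof}
Equation \eqref{newton} is a uniquely solvable finite linear system with holomorphic coefficients. So $(w,\mu)$ is holomorphic on $\cO$ and real for real arguments. In the reversible case, $\theta\mapsto-\theta$ changes $G,\cM,\Omega,\chi,R$ into $\iota G\iota$, $\iota\cM\iota$, $-\iota\Omega\iota$, $-\chi\iota$, $\iota R$. Then $(\iota w(-\theta),\mu)$ also solves \eqref{newton}, and by uniqueness $q_+$ is symmetric.

On $\cO':=X(\g^3/2)$ each derivative of an increment costs at most $C\g^{-3}$, and $D^{-1}$ costs $\g^{-1}$. So the norms in (i) increase by at most $C\g^5\le\g$.

For (ii) we use the norm $\|\cdot\|_{\sigma-s}$ on $\cO'$, and note that $\ee^{-Ks}=\g^{20}$. Cauchy estimates give $\partial R=O(\g^{17})$. Use \eqref{ib} and \eqref{GE} on the harmonics $0<|\nu|\le K$, and the bound $\|\Omega\|_\sigma\le C$ on the higher ones. This gives
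\[
\Omega=\av\Omega+\chi^T\ell-\ell^T\chi+O(\g^{16}).
\]
Hence \eqref{ia} and \eqref{GE} yield $G^T\cL(Gw)=\cN w+O(\g^{33})$.

The function in brackets in \eqref{newton} has only harmonics $|\nu|>K$, and its norm $\|\cdot\|_\sigma$ is $O(\g^{16})$. In the smaller strip it is therefore $O(\g^{36})$. Likewise $\cL(1-\Pi)(Gw)=O(\g^{36})$, since $Gw$ has degree at most $2K$. The quadratic remainder in the expansion of $E$ is $O((K^2\g^{18})^2)=O(\g^{32})$. Altogether $\|R_+\|_{\sigma-s}\le C\g^{32}\le\g_+^{20}$.

Finally $|W_+-W|\le C\g^{17}\le\g^9/4$ on $\cO'$. Define
\[
X_+:=\{\xi\in\cO'\cap\T^r:W_+(\xi)\le\textstyle\inf_{\cO'\cap\T^r}W_++\g_+^9\}.
\]
The infimum in (iii) is attained on $X$, and $\g_+^9\le\g^9/2$. So $X_+$ is a non-empty closed subset of $X$. Since $X_+\subset X_+(\g_+^3)\subset\cO'$, (iii) holds at step $j+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Take $\xi\in\bigcap_jX_j$. The functions $h_j(\cdot,\xi)$ converge in $\|\cdot\|_{\rho/4}$, together with two derivatives, to a limit of size $O(\g_0)$. Moreover $R_j\to0$, and $\lambda_j(\xi)=O(\g_j^3)$ by the proof of Lemma \ref{sign}. The limit solves $E=0$. It gives an $\om$-torus with $\|u\|_{\rho/4}\le C\g_0\le\delta$.
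\end{proof}

\section{Necessity of the conditions}\label{s4}

Here we prove Theorem \ref{t2}. Choose $\delta<\rho$ so that $|\partial^2H_0(I)-S|\le1/(4|S^{-1}|)$ for $|I|\le\delta$, and fix $\sigma>0$. On that ball
\begin{equation}\label{twist}
|\partial H_0(I)-\bar\om|\ge|I|/C .
\end{equation}

\subsection{The perturbation}

\begin{lemma}\label{plane}
After adding to $H_0$, if necessary, an arbitrarily small multiple of $|I|^2$, there is a plane on which $S$ is definite and which contains a primitive vector $k\in\{0\}\times\Z^r$.
\end{lemma}

\begin{proof}
Definiteness is an open condition, so a real vector $k\ne0$ in $\{0\}\times\R^r$ is enough. Suppose first that $S_{BB}$ is definite. If $r\ge2$ there is nothing to prove. If $r=1$, the second matrix in Condition \ref{c1} is invertible and has an eigenvalue with the sign of $S_{BB}$. That matrix represents $S$ on the $S$-orthogonal complement $k^\perp$, so we obtain the plane.

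Otherwise take $k$ with $Sk\cdot k=0$. The form $S$ is non-degenerate on $k^\perp/\R k\ne\{0\}$. So $k$ lies in a plane on which $S$ is semidefinite, and adding $t|I|^2$ with $t$ of the right sign makes it definite.
\end{proof}

By a unimodular change of $\beta$ and by \eqref{scale}, we may assume that $k$ is the direction of $B_1$ and that $Sk\cdot k=1$. These operations preserve \eqref{twist} on the image of the ball, and they turn $\|u\|_\sigma\le\delta$ into $\|u\|_\sigma\le C$. The Schur complement $\hat S$ of the entry $Sk\cdot k$ is invertible and has a positive eigenvalue. Choose $e\in\R^{d+r-1}$ with $e\cdot\hat S^{-1}e=1$.

Write $s=\beta_1$ and $I=\e J$, with $J=(Y,p)$, where $\e p=B_1$ and $\e Y$ collects the other actions. We take
\begin{equation}\label{P2}
P=\e^2\big(c(s)\,e\cdot Y+U(s)+\eta\sin s\,\cos(\nu\cdot\alpha)\big),
\end{equation}
with trigonometric polynomials $c$ and $U$. This is an entire function of $(\varphi,I)$, and it is $O(\e)$ on the original domain if $\eta\le\ee^{-\rho|\nu|}$.

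If $H_0$ is reversible and Condition \ref{c1} fails, then $S_{AB}=0$, and the forms $S_{AA}$ and $S_{BB}$ take non-zero values of a common sign. In that case no correction of $H_0$ is needed, and $e$ can be chosen with only $A$-components. Then \eqref{P2} is reversible.

Set $D_\e:=\e^{-1}D$ and
\[
h(J,s):=\e^{-2}\big(H_0(\e J)-H_0(0)-\e\bar\om\cdot J\big)+c(s)\,e\cdot Y+U(s),
\]
which is analytic also at $\e=0$. An $\om$-torus satisfies
\begin{equation}\label{eq2}
D_\e(a,b)=\partial_Jh,\qquad D_\e J=-\partial_\varphi\big(h+\eta\sin s\,\cos(\nu\cdot\alpha)\big).
\end{equation}

Fix smooth functions $V^\sharp$ and $c^\sharp$ on $\T$ such that the only critical points of $V^\sharp$ are $s_*=0$ and $s_*=\pi$, and near them
\[
V^\sharp={\rm const}\mp\tfrac14(s-s_*)^2,\qquad c^\sharp=\sqrt{1\pm\tfrac12}\,(s-s_*),
\]
with the upper signs at $0$. Then $U^\sharp:=V^\sharp+\frac12(c^\sharp)^2$ equals ${\rm const}+\frac12(s-s_*)^2$ near both points. Given $N\ge2$, let $c$ and $U_0$ be trigonometric polynomials which are close to $c^\sharp$ and $U^\sharp$ in $C^3$ and have the same jets of order $2N+2$ at $0$ and $\pi$. Put
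\[
U=U_0+\sum_{s_*}\sum_{i=2}^Nt_{s_*,i}\,\phi_{s_*,i},
\]
where the trigonometric polynomial $\phi_{s_*,i}$ agrees to order $2N+2$ with $(s-s_*)^{2i}$ at $s_*$, and with $0$ at the other point.

For $\e=0$ and $t=0$, eliminating $J$ from $\nabla h=0$ leaves $(U_0-\frac12c^2)'=0$. So the critical points of $h$ are the two points $(0,s_*)$, and they are non-degenerate. They remain critical, with the same Hessian, for all $\e$ and $t$.

For $Y=0$ the quadratic part of $h$ there is $\frac12p^2+\frac12(s-s_*)^2$. We use the classical analytic normal form of a system with one degree of freedom at a non-degenerate minimum, with $Y,\e,t$ as parameters. It gives canonical coordinates near $(0,s_*)$ in which $Y$ is unchanged, the angles conjugate to $Y$ are shifted by functions of $(J,s)$, the pair $(s,p)$ is replaced by $z=(s'+\ii p')/\sqrt2$, and
\[
h=\cK(Y,\cJ),\qquad \cJ=|z|^2 .
\]

\begin{lemma}\label{iso}
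For small $\e$ one can choose $t=t(\e)$, with $t(\e)\to0$, so that near both critical points
\begin{equation}\label{isoeq}
|\partial_\cJ\cK-1|\le C_N\big(|\partial_Y\cK|+\cJ^N\big).
\end{equation}
\end{lemma}

\begin{proof}
By non-degeneracy $\partial_Y^2\cK(0,0)$ is invertible. So $\partial_Y\cK=0$ defines $Y=Y(\cJ)=O(\cJ)$, and $|Y-Y(\cJ)|\le C_N|\partial_Y\cK|$. Set $\Phi(\cJ):=\cK(Y(\cJ),\cJ)$. Then $\Phi'=\partial_\cJ\cK(Y(\cJ),\cJ)$ and $\Phi'(0)=1$. It suffices to make the coefficients of $\cJ^2,\dots,\cJ^N$ in $\Phi$ vanish.

They vanish at $\e=0$, $t=0$, because $h$ is then quadratic up to order $2N+2$. At these values the derivative of $\Phi$ with respect to $t_{s_*,i}$ is the average of $\phi_{s_*,i}$ on the circle $|z|^2=\cJ$, $Y=Y(\cJ)$. It equals $C_i\cJ^i+O(\cJ^{i+1})$ with $C_i>0$ at $s_*$, and $O(\cJ^{N+1})$ at the other point. The Jacobian in $t$ is thus triangular and invertible, and the implicit function theorem applies.
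\end{proof}

It remains to choose $\e$, $\nu$, $\eta$ and $N$. Let $\Theta$ be a large constant, to be fixed in Lemma \ref{apriori} independently of $N$. Since $d\ge2$, Dirichlet's theorem gives $\sd(K)\le C/K$. Hence $\sd(2\Theta K)\le\sd(K)/\Theta$ for arbitrarily large $K$: otherwise, for some $K$, we would have $\sd((2\Theta)^jK)\ge\Theta^{-j}\sd(K)$ for all $j$. For these values of $K$ take
\[
\e=\om\cdot\nu=\sd(2\Theta K),\quad |\nu|\le2\Theta K,\qquad \eta=\ee^{-\varrho K},\quad \varrho:=2\Theta\rho+\sigma,\qquad N\ge\frac{3\varrho}{2\sigma}.
\]
We keep $N$ fixed and let $K\to\infty$. The Bryuno condition implies $\sd(K)^{-1}=\ee^{o(K)}$, so also $\e^{-1}=\ee^{o(K)}$.

\subsection{The resonance}

\begin{lemma}\label{apriori}
If $\Theta$ is large enough, then for large $K$ any $\om$-torus as in Theorem \ref{t2} satisfies
$\|(a,s-s_*,J)\|_{\sigma/3}\le\ee^{-\sigma K/3}$, with $s_*=0$ or $s_*=\pi$.
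\end{lemma}

\begin{proof}
Let $|\cdot|_2$ be the normalised $L^2$ norm and $\tilde F:=F-\av F$. We write $\zeta$ for any quantity bounded by $\ee^{-\sigma K+o(K)}$, such as $\eta|\nu|$. The constants $C$ in this proof involve only the $C^3$ norms of $c$ and $U$, so they do not depend on $N$ or $\Theta$. Splitting the harmonics at $K$, we get for each component $F$ of $(a,b,J)$
\begin{equation}\label{poinc}
|\tilde F|_2\le\Theta^{-1}|D_\e F|_2+\zeta .
\end{equation}
The second equation in \eqref{eq2} then gives $|\tilde J|_2\le C\Theta^{-1}(1+|J|_2)+\zeta$. The average of the first, together with \eqref{twist}, gives $|\av J|\le C(1+|\tilde J|_2)$. So $|\av J|\le C$ if $\Theta$ is large.

With $X=(J,s)$ it follows that $|\nabla h(X)-\nabla h(\av X)|\le C|\tilde X|$. The left sides of \eqref{eq2} have zero average, hence
\[
|\nabla h(\av X)|+|D_\e(a,b,J)|_2\le C|\tilde X|_2+\zeta .
\]
For large $\Theta$, \eqref{poinc} yields $|(a,b,\tilde J)|_2\le\zeta$, and then $|\nabla h(\av X)|\le\zeta$. By non-degeneracy, $\av X$ is within $\zeta$ of one of the points $(0,s_*)$. To conclude, sum the bounds $|F_{\nu'}|\le(|F|_2\|F\|_\sigma)^{1/2}\ee^{-\sigma|\nu'|/2}$.
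\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Suppose that a torus exists for arbitrarily large admissible $K$. By Lemma \ref{apriori} it lies in the domain of the normal form. The functions $F=Y$ and $F=\cJ$ are first integrals of $h$. On the torus they therefore satisfy $D_\e F=O(\eta|\nu|)$, and $\|F\|_{\sigma/3}=O(1)$. Splitting the harmonics at $K'=3\varrho K/\sigma$ we find
\[
\sup|F-\av F|\le C_N\big((K')^d\,\sd(K')^{-1}\eta|\nu|+\eta\big)=\eta\,\ee^{o(K)} .
\]
Averaging the equations for the new angles conjugate to $Y$ gives $\av{\partial_Y\cK}=O(\eta|\nu|)$. Hence $|\partial_Y\cK|\le\eta\,\ee^{o(K)}$ on the whole torus. Since $z=O(\ee^{-\sigma K/3})$, \eqref{isoeq} and the choice of $N$ imply $(\partial_\cJ\cK-1)z=o(\eta)$.

The equation for $z$ is
\[
D_\e z=-\ii(\partial_\cJ\cK)z-\eta\,(\partial_pz)\cos s\,\cos(\nu\cdot\alpha)+O(\eta|\nu||\sin s|).
\]
By Lemma \ref{apriori} both $|\nu|\sin s$ and $\nu\cdot a$ tend to zero. Therefore
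\[
D_\e z+\ii z=\eta\big(z_1\cos(\nu\cdot\theta)+o(1)\big),
\]
where $z_1$ is a constant of modulus $1/\sqrt2$. As $\om\cdot\nu=\e$, the harmonic $-\nu$ of the left side vanishes. That of the right side does not, a contradiction.
\end{proof}

\section{Destruction of H\"older tori}\label{s5}

Here we prove Theorem \ref{t3}. A H\"older bound does not make the oscillations exponentially small, so isochrony of finite order is no longer enough. Instead we place every equilibrium on a sphere filled by orbits of exactly the same period. The perturbation will involve only four of the angles $\beta$, so we may take $r=4$. Fix
\[
\vartheta:=\frac{\upsilon}{2\tau+d+1},\qquad N\ \hbox{even},\qquad (N-1)\vartheta^2\ge2 .
\]

\subsection{Isochronous spheres}

Write $\beta=(z,y)\in\T^2\times\T^2$. Let $v$ be a smooth function on $\T$ whose only critical points are $0$ and $\pi$, and which is quadratic near them with $v''=\mp\frac12$. Near each of the four critical points $z_*$ of $v(z_1)+v(z_2)$ we measure $z$ from $z_*$, and we denote the Hessian by $\diag(q_1,q_2)$, with $q_i=\pm\frac12$.

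Let $\mathsf a^\sharp:\T^4\to\R^4$ be smooth and equal to $(f_*z_2,0,0,0)$ for $z$ near $z_*$, where $f_*:=\sqrt{(1-q_1)(1-q_2)}$. The operator
\[
\cA z:=\big(D_\e^2z_1+f_*D_\e z_2+q_1z_1,\ \ D_\e^2z_2-f_*D_\e z_1+q_2z_2\big),\qquad D_\e=\e^{-1}D,
\]
has a Hermitian symbol. At the harmonic $\nu'$ its determinant is $(x^2-1)(x^2-q_1q_2)$, with $x=\om\cdot\nu'/\e$ and $q_1q_2=\pm\frac14$. If $\e=\om\cdot\nu$ with $\nu$ primitive, then $x\neq\pm\frac12$. So the real kernel of $\cA$ consists of the functions
\begin{equation}\label{ker}
z=t\,\Big(\frac{\cos(\nu\cdot\theta+\phi)}{\sqrt{1-q_1}},\ \frac{\sin(\nu\cdot\theta+\phi)}{\sqrt{1-q_2}}\Big),\qquad t,\phi\in\R .
\end{equation}
On each of them the quantity
\[
\cJ(z):=\kappa_0^{-1}\big((1-q_1)z_1^2+(1-q_2)z_2^2\big)
\]
is constant. We fix $\kappa_0>0$ so small that the local formulae above hold for $\cJ\le3$.

Let $w$ be smooth on $\T$, with critical points exactly at the multiples of $\pi/2$. We require $w=\sin^Ny$ near $0$ and $\pi$, and $w=1-\cos^Ny$ near $\pm\pi/2$. For each multiple $y_*$ of $\pi/2$ consider two arcs $\Delta_1=\Delta_2=0$ in the space of $(\cJ,y)\in[0,\infty)\times\T^2$, and a function $R$ near each of them:
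\[
\begin{array}{lll}
\Delta_1=\sin y_1-\cJ,\quad&\Delta_2=\sin(y_2-y_*),&R=\Delta_1^N+w(y_2);\\[1mm]
\Delta_1=\cos y_1-\cJ,&\Delta_2=\sin(y_2-y_*-\cJ),\quad&R=1-\Delta_1^N+w(y_2-\cJ).
\end{array}
\]
We take the branch $y_2=y_*$ in the first case and $y_2=y_*+\cJ$ in the second. The eight arcs are disjoint, since $\cJ\le1<\pi/2$ on them. Their endpoints are the sixteen critical points of $w(y_1)+w(y_2)$ on $\cJ=0$. Near each arc
\begin{equation}\label{R}
R={\rm const}\pm\Delta_1^N\pm\Delta_2^N ,
\end{equation}
and $R=w(y_1)+w(y_2)$ on $\cJ=0$ near the endpoints. By a partition of unity we extend $R$ to a smooth function equal to $w(y_1)+w(y_2)$ both for $\cJ=0$ and for $\cJ\ge2$. Set
\[
V^\sharp(z,y):=v(z_1)+v(z_2)+\varsigma R(\cJ(z),y),
\]
where $R$ means $w(y_1)+w(y_2)$ away from the points $z_*$.

For small $\varsigma>0$, $|\nabla_zV^\sharp|$ is bounded below by a multiple of the distance from $z$ to the points $z_*$. The preimages of the arcs are disjoint analytic $2$-spheres in $\T^4$, because $d\Delta_1$ and $d\Delta_2$ are independent on them. Call their union $\Sigma$. The critical points of $V^\sharp$ are exactly the \emph{poles} of these spheres, that is, their points with $z=z_*$. Both $V^\sharp$ and $\mathsf a^\sharp$ are analytic near $\Sigma$.

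\begin{lemma}\label{cartan}
There are real-analytic $V$ and $\mathsf a$ on $\T^4$ such that $V-V^\sharp$ and $\mathsf a-\mathsf a^\sharp$ vanish on $\Sigma$ with all derivatives up to order $N$, and the critical points of $V$ are the poles.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the sheaf of real-analytic germs vanishing on $\Sigma$; it is coherent. By Cartan's Theorems A and B \cite{Ca}, a coherent real-analytic sheaf on $\T^4$ is generated by global sections and has vanishing first cohomology. Apply this to $\mathcal I^{N+1}$. We obtain an analytic $V_0$ with $V^\sharp-V_0\in\mathcal I^{N+1}$ near $\Sigma$, and finitely many global generators $g_i$ of $\mathcal I^{N+1}$. A partition of unity gives $V^\sharp=V_0+\sum\phi_ig_i$ with $\phi_i$ smooth.

Define $V$ by replacing each $\phi_i$ with a $C^1$-close trigonometric polynomial. Then $|\nabla(V-V^\sharp)|$ is at most an arbitrarily small multiple of ${\rm dist}(\cdot,\Sigma)^N$. Near a pole this distance is comparable with $|\Delta|$, and $|\nabla V^\sharp|\ge(|z|+|\Delta|^{N-1})/C$. Elsewhere $|\nabla V^\sharp|$ is bounded below. So $V$ and $V^\sharp$ have the same critical points. The same construction gives $\mathsf a$.
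\end{proof}

By Dirichlet's theorem there are primitive vectors $\nu$, with $|\nu|\to\infty$, such that $0<\e:=\om\cdot\nu\le C/|\nu|$. Set $\eta:=\ee^{-|\nu|^2}$ and
\begin{equation}\label{H3}
H=\om\cdot A+\tfrac12TA\cdot A+\tfrac12|B-\e\mathsf a(\beta)|^2+\e^2\big(V(\beta)+\eta\sin\beta_1\cos(\nu\cdot\alpha)\big).
\end{equation}
Then $|H-H_0|_\rho=O(\e)$ for some fixed $\rho>0$. With $F_{ij}:=\partial_j\mathsf a_i-\partial_i\mathsf a_j$, an $\om$-torus satisfies
\begin{equation}\label{eq3}
D_\e^2b+F(\beta)D_\e b+\nabla V(\beta)=-\eta\cos\beta_1\cos(\nu\cdot\alpha)\,e_1,\qquad D_\e^2a=O(\eta|\nu|),
\end{equation}
where $e_1$ is the first basis vector.

\subsection{The resonance}

From now on constants may depend on $C_0$ and $N$, but not on $\nu$.

\begin{lemma}\label{interp}
Let $\mathcal P$ be one of the operators $D$, $D_\e^2$ and $\cA$. Let $\psi$ have bounded $\upsilon$-H\"older norm, and assume $\sup|\mathcal P\psi|\le t$ with $0<t\le1$. If $\mathcal P=\cA$, assume also $t^\vartheta|\nu|\le1$. Then $\psi$ is uniformly within $Ct^\vartheta$ of the kernel of $\mathcal P$.
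\end{lemma}

\begin{proof}
Put $K=t^{-1/(2\tau+d+1)}$. A smooth Fourier cut-off gives $\psi_K$, with harmonics $|\nu'|\le K$, such that $\sup|\psi-\psi_K|\le CK^{-\upsilon}$. On these harmonics the non-zero eigenvalues of the symbol of $\mathcal P$ have modulus at least $K^{-2\tau}/C$. This is clear for $D$ and $D_\e^2$. For $\cA$ it follows from the form of the determinant, since $K\ge|\nu|$ and $x-k/2=\om\cdot(2\nu'-k\nu)/(2\e)$ for $k=\pm1,\pm2$. So $\psi_K$ is within $CK^{2\tau+d}t=C/K$ of the kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Suppose that \eqref{H3} has a torus of H\"older norm at most $C_0$ for infinitely many $\nu$. Landau's inequality along the orbits and \eqref{eq3} give
\[
\sup|D_\e b|^2\le C\sup|b|\,\sup|D_\e^2b|\le C\sup|b|\,\big(1+\sup|D_\e b|\big).
\]
Thus $Db=O(\e)$. Lemma \ref{interp} gives $b=O(\e^\vartheta)$, and then $D_\e b\to0$. Averaging \eqref{eq3} we get $\nabla V(\beta_0)\to0$. So, along a subsequence, $\beta$ converges uniformly to a pole.

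Near that pole, by \eqref{R} and Lemma \ref{cartan}, the first equation in \eqref{eq3} becomes
\begin{subequations}
\begin{align}
\cA z&=-\eta\cos\beta_1\cos(\nu\cdot\alpha)\,e_1+O(|\Delta|^{N-1}),\label{ez}\\
D_\e^2y_i&=k_i(\beta)\Delta_i^{N-1}+O(|\Delta|^N),\qquad i=1,2,\label{ey}
\end{align}
\end{subequations}
where the continuous functions $k_i$ do not vanish at the pole.

Let $\bar\Delta:=\max_i\sup|\Delta_i|$ on the torus, so that $\bar\Delta\to0$. Let $\osc\Delta$ be the larger of the oscillations of $\Delta_1$ and $\Delta_2$ on the torus. We claim that
\begin{equation}\label{osc}
\bar\Delta\le2\osc\Delta .
\end{equation}
Otherwise some $\Delta_i$ has constant sign and modulus at least $\bar\Delta/2>0$. Then the right side of \eqref{ey} has non-zero average, which is impossible.

In particular $\bar\Delta=O(\e^\vartheta)$. The right sides of \eqref{ez} and \eqref{ey} are bounded by $t:=C(\bar\Delta^{N-1}+\eta)$, and $t^\vartheta\le C(\e^2+\eta^\vartheta)\le1/|\nu|$. By Lemma \ref{interp}, $y$ is within $Ct^\vartheta$ of a constant, and $z$ is within $Ct^\vartheta$ of a function \eqref{ker}. Since $\Delta$ depends only on $\cJ(z)$ and $y$, \eqref{osc} gives
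\[
\bar\Delta\le Ct^\vartheta\le C(\bar\Delta^2+\eta^\vartheta).
\]
Hence $\bar\Delta=O(\eta^\vartheta)$ and $\bar\Delta^{N-1}=O(\eta^2)$.

Lemma \ref{interp} also gives $a=O((\eta|\nu|)^\vartheta)$, so $\nu\cdot a\to0$. Therefore \eqref{ez} reads
\[
\cA z=\pm\eta\cos(\nu\cdot\theta)\,e_1+o(\eta).
\]
The left side is orthogonal in $L^2$ to the function \eqref{ker} with $t=1$ and $\phi=0$. The right side is not, a contradiction.
\end{proof}

\section{Destruction of continuous tori}\label{s6}

For $j=1,2$ set $Z_j:=\sqrt{1+B_j}\,\ee^{\ii\beta_j}$, and define for $|B|<1$
\begin{equation}\label{f}
f:=2\,{\rm Re}\big(\bar Z_1Z_2+g(\alpha)(\bar Z_1+\ii\bar Z_2)\big),\qquad
g(\alpha):=\sum_{0\ne\nu\in\Z^2\times\{0\}}\ee^{-|\nu|}\,\ee^{\ii\nu\cdot\alpha}.
\end{equation}
Let $\mathcal E$ be the set of $\e$ such that $|\om\cdot\nu-2\e|<|\e|\,\ee^{-|\nu|}$ for some non-zero $\nu\in\Z^2\times\{0\}$. It is open. It is dense because it contains the numbers $\om\cdot\nu/2$.

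\begin{proof}[Proof of Theorem \ref{t4}]
Suppose that a torus as in the statement exists for some $\e\in\mathcal E$. The actions $A_3,A_4,B_3,B_4$ are first integrals, so they are constant on it. The equations $Da_1=A_3$ and $Da_2=A_4$ give $a_1=a_2=0$. The equations $Db_3=B_1$ and $Db_4=B_2$ give
\begin{equation}\label{mass}
\av{|Z_1|^2}=\av{|Z_2|^2}=1 .
\end{equation}
The equations $\dot Z_j=\ii\,\partial H/\partial\bar Z_j$ are linear on the torus. For $Z=(Z_1,Z_2)$ they read
\[
(\om\cdot\nu-Q)Z_\nu=\e g_\nu\begin{pmatrix}1\\ \ii\end{pmatrix},\qquad
Q=\begin{pmatrix}B_3&\e\\ \e&B_4\end{pmatrix}.
\]
The eigenvalues $\lambda_\pm$ of $Q$ are distinct. Let $\zeta_\pm$ be the components of $Z$ along the corresponding eigenvectors $(\cos\phi,\sin\phi)$ and $(-\sin\phi,\cos\phi)$. Then
\begin{equation}\label{zeta}
(\om\cdot\nu-\lambda_+)\zeta_{+,\nu}=\e g_\nu\ee^{\ii\phi},\qquad
(\om\cdot\nu-\lambda_-)\zeta_{-,\nu}=\ii\e g_\nu\ee^{\ii\phi}.
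\end{equation}
The product $\overline{\zeta_{+,\nu}}\,\zeta_{-,\nu}$ is purely imaginary if $g_\nu\ne0$, and zero if $g_\nu=0$. Parseval's identity and \eqref{mass} therefore give
\[
0=\av{|Z_1|^2-|Z_2|^2}=\cos2\phi\ \av{|\zeta_+|^2-|\zeta_-|^2},\qquad \av{|\zeta_+|^2+|\zeta_-|^2}=2 .
\]

The bounds on $b$ and $B$ imply $|\av{Z_j}|\ge\sqrt{3/4}\,\cos(1/4)$, so $|\av Z|^2>1$. Since $g_0=0$, we have $Q\av Z=0$. Hence one eigenvalue is zero and its component has mean square larger than $1$. The other component, which we call $\zeta$, has mean square smaller than $1$. It follows that $\cos2\phi=0$, that is $B_3=B_4$. The non-zero eigenvalue is then $\pm2\e$, and \eqref{zeta} gives
\[
|\e|\,\ee^{-|\nu|}=|\om\cdot\nu\mp2\e|\,|\zeta_\nu|\le|\om\cdot\nu\mp2\e|
\]
for every non-zero $\nu\in\Z^2\times\{0\}$. Replacing $\nu$ by $-\nu$ if necessary, this contradicts $\e\in\mathcal E$.
\end{proof}

\begin{rmk}\label{open}
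The following questions are not settled here.
\begin{enumerate}
\item For convex $H_0$, our perturbations form a sequence tending to zero and are not multiples of one function. The case of $H_0+\e f$, with a threshold for $\e$ allowed to depend on $f$, remains open.
\item Theorems \ref{t2} and \ref{t3} do not exclude tori which violate the stated bounds. For $r\le3$ we exclude only tori which are small in a fixed strip.
\item All our counterexamples depend on the actions as well as on the angles.
\item The frequency is fixed throughout, so nothing is claimed about persistence for most frequencies.
\end{enumerate}
\end{rmk}

\end{document}
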